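# Quantum cluster positivity for prime-power symmetrizers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A quantum seed in the sense of Berenstein–Zelevinsky [BZ] comes with an integer $N\times n$ matrix $\tilde B=(b_{ij})$, with columns $b_1,\dots,b_n$ and top square block $B$. It also comes with an integral skew form $\Lambda$ on $\mathbb Z^N$ such that
$$\Lambda(b_i,m)=d_im_i,\qquad d_i>0 .$$
Thus the $b_i$ are linearly independent, and $d_ib_{ij}=-d_jb_{ji}$. The quantum torus of the seed has basis $X^m$, with $X^mX^{m'}=q^{\Lambda(m,m')/2}X^{m+m'}$.

The **quantum positivity conjecture** says that every quantum cluster monomial, expanded in the basis $X^m$ of any seed, has coefficients in $\mathbb N[q^{\pm1/2}]$.

### Previous results

At $q=1$, positivity is due to Lee–Schiffler [LS] and Gross–Hacking–Keel–Kontsevich [GHKK]. For skew-symmetric $B$, the quantum conjecture was proved by Kimura–Qin [KQ] in the acyclic case and by Davison [Da] in general.

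For unequal $d_i$ it is known in rank two (Rupel [R1]) and for orbifolds (Huang [Hu]). Recently Tang [T] proved it in rank three, assuming the mutation-acyclic case. He quotes that case from a companion manuscript, which he describes as not yet public.

### Results

**Theorem A.** Let $L=\operatorname{lcm}(d_1,\dots,d_n)$. The quantum positivity conjecture holds, for all seeds, all frozen parts and all compatible $\Lambda$, in each of the following cases.

- **(a)** There is a prime $p$ such that $L/\operatorname{lcm}(d_i,d_j,d_k)$ is a power of $p$ for all distinct $i,j,k$. In particular, it holds **whenever the $d_i$ are, up to a common factor, powers of one prime**, with no condition on the rank or the mutation class.
- **(b)** $B$ is mutation-equivalent to an acyclic matrix.
- **(c)** $B$ lies in the class $\mathfrak P$ generated from the $1\times1$ zero matrix by mutations and triangular extensions.

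Parts (a) and (c) are new. Part (a) contains Davison's theorem, the orbifold case and all of rank three, and its proof uses no earlier positivity theorem. It covers all symmetrizers with values in $\{1,2,4\}$ or $\{1,3\}$. It therefore settles the conjecture for every quantum cluster algebra whose symmetrizers are proportional to squared root lengths of an irreducible finite or affine root system.

Part (b) is an independent proof of the statement announced in [T]. It yields the positivity conjectured by Rupel [R2] for valued quiver Grassmannians (Section 6).

Part (c) combines our main construction with a theorem from Fei's preprint [F]; nothing else here depends on [F]. By Cao [C], the class $\mathfrak P$ contains the exchange matrices of double Bruhat cells and unipotent cells of symmetrizable Kac–Moody groups.

All three parts follow from one criterion, whose hypothesis is defined in Section 2.

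**Theorem B.** If $B$ is liftable over some algebraically closed field, then quantum positivity holds.

We do not prove the conjecture for every $B$. Section 6 gives a $4\times4$ matrix that is not liftable.

### An analogy, and the idea

Dönmez and Reineke [DR] realize the quiver Grassmannians of a rigid module $T$ over a path algebra $A$ as moduli of *full* modules $\tilde M=(T\twoheadrightarrow M)$ over the one-point extension $A[T]$. Their key point is that $\operatorname{Ext}^2$ vanishes on full modules. This follows from a fact valid over any hereditary algebra:

> **(V)** If $T$ is rigid, $U\subset T^a$ and $T^b\twoheadrightarrow M$, then $\operatorname{Ext}^1(U,M)=0$.

The extension vertex therefore behaves like an ordinary framing, except that its multiplicities $\langle T,S_i\rangle$ may be negative. By their formula for the Euler form, the cluster exponents are $m_i=\langle\tilde M,S_i\rangle-\langle S_i,\tilde M\rangle$.

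Our construction resembles this picture. The cohomology of framed quiver moduli carries operators that add or remove a simple module. We axiomatize such operators for framings of arbitrary sign, and prove that the resulting graded vector spaces can be mutated. The axioms make sense for unequal $d_i$, for quivers with cycles and in characteristic $p$; the last is what gives (a). The geometry is an analogy only, but (V) itself is used in Sections 5 and 6.

The axioms are a variant of the relations of shifted quiver Yangians [GLY], with kernels like those of quiver Hecke algebras. For one vertex they give a Clifford algebra, as in [X]. Mutation is an odd reflection, a link observed for special quivers in [Ba].

## 2. Mutation, lifts and kernels

Write $[a]_+=\max(a,0)$. Primes denote the seed mutated at $k$, which has the same $d_i$. Let $\mathbf 1_k$ be the $k$th unit vector, and put
$$\varphi(m)=m-2m_k\mathbf 1_k+m_k[b_k]_+,\qquad l_j=[-b_{kj}]_+ .$$
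Then $\varphi$ is an involution fixing $b_k$. We have $b_k'=-b_k$, and $b_j'=\varphi(b_j+l_jb_k)$ for $j\ne k$. For $m_k=r\ge0$, the exchange relation and the $q$-binomial theorem give [BZ, §4]
$$X'^{\,m}=\sum_{j}\begin{bmatrix}r\\ j\end{bmatrix}X^{\varphi(m)-jb_k},\qquad X^{m}=\sum_j\begin{bmatrix}r\\ j\end{bmatrix}X'^{\,\varphi(m)-jb_k},\tag{1}$$
where
$$\sum_j\begin{bmatrix}r\\ j\end{bmatrix}y^j=\prod_{0\le j<r}\big(1+q^{d_k(2j+1-r)/2}y\big).$$

Let $\Bbbk$ be an algebraically closed field. Identify divisors on $\Bbbk^\times$ with elements of the group ring $\mathbb Z[\Bbbk^\times]$, and let a bar denote inversion. Let $Z_a$ be the divisor of $s^a-1$, with multiplicities. Then
$$Z_aZ_b=\gcd(a,b)\,Z_{\operatorname{lcm}(a,b)},\qquad Z_a\mid Z_b\ \text{ if }a\mid b.\tag{2}$$
Put $d_{ij}=\operatorname{lcm}(d_i,d_j)$.

A **lift** of $B$ is a matrix $\alpha$ with entries $\alpha_{ij}\in Z_{d_{ij}}\mathbb Z[\Bbbk^\times]$ such that
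$$\alpha_{ii}=0,\qquad \alpha_{ji}=-\overline{\alpha_{ij}},\qquad \deg\alpha_{ij}=d_ib_{ij}.$$
It is **coherent** if each entry has all its coefficients $\ge0$ or all $\le0$. For coherent $\alpha$, define $\mu_k\alpha=\alpha'$ by
$$\alpha'_{ij}=\begin{cases}-\alpha_{ij}&k\in\{i,j\},\\ \alpha_{ij}+\alpha_{ik}\alpha_{kj}/d_k& b_{ik},b_{kj}>0,\\ \alpha_{ij}-\alpha_{ik}\alpha_{kj}/d_k& b_{ik},b_{kj}<0,\\ \alpha_{ij}&\text{otherwise.}\end{cases}$$
By (2), this is a lift of $\mu_kB$. If it is coherent, then $\mu_k\alpha'=\alpha$. We call $B$ **liftable** if it has a coherent lift that stays coherent under every sequence of mutations.

Write a coherent lift as $\alpha_{ij}=\sum_hn_h[h]Z_{d_{ij}}$, with $h$ taken modulo $d_{ij}$th roots of unity. A **kernel** for $\alpha$ is a family
$$R_{ij}(u,x)=c_{ij}\prod_h\big(u^{d_{ij}/d_i}-h^{d_{ij}}x^{d_{ij}/d_j}\big)^{n_h},\qquad c_{ij}\in\Bbbk^\times,$$
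with $R_{ii}=1$ and $R_{ij}(u,x)R_{ji}(x,u)=1$. Kernels exist: choose $c_{ij}$ freely for $i<j$.

The function $R_{ij}$ is homogeneous of degree $d_ib_{ij}$ for the weights $d_i,d_j$, and $R_{ij}(s^{d_i},1)$ has divisor $\alpha_{ij}$. These two properties determine it up to a scalar. If $b_{ij}\ge0$, it is a polynomial in which both $u^{b_{ij}}$ and $x^{-b_{ji}}$ occur.

## 3. Modules

Fix a seed and a kernel. Write $\{\,,\}$ for the anticommutator and $\operatorname{Res}$ for the coefficient of the $(-1)$st power of the variable. In Sections 3 and 4, the letter $p$ denotes a polynomial.

**Definition.** A *module* is a finite-dimensional vector space $V=\bigoplus V_{m,s}$, graded by *weight* $m\in\mathbb Z^N$ and *degree* $s\in\mathbb Z$. For $1\le i\le n$ it carries operators $e_i(p),f_i(p)$, linear in $p\in\Bbbk[x]$, and an invertible element $\psi_i(u)\in\operatorname{End}(V)[u^{\pm1}]$. These satisfy:

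- **(M0)** On $V_m$, the operators $e_i(x^r)$ and $f_i(x^r)$ have weights $b_i$ and $-b_i$, and degree $d_i(2r+1+m_i)$. The coefficient of $u^{m_i-r}$ in $\psi_i(u)$ has weight $0$ and degree $2d_ir$.
- **(M1)** The coefficients of all the $\psi_i$ commute.
- **(M2)** $\psi_i(u)e_j(p)=e_j(R_{ij}(u,x)p)\,\psi_i(u)$ and $\psi_i(u)f_j(p)=f_j(R_{ij}(u,x)^{-1}p)\,\psi_i(u)$.
- **(M3)** $\{e_i(p),f_j(p')\}=\delta_{ij}\operatorname{Res}(pp'\psi_i)$.

In (M2) we expand in powers of $x$. This makes sense because (M0) forces $e_j(x^r)=f_j(x^r)=0$ for large $r$.

The *character* of $V$ is
$$\chi(V)=\sum_{m,s}\dim V_{m,s}\;q^{s/2}X^m .$$
It is additive over graded composition series.

**Example.** Suppose $m_i\ge0$ for all $i\le n$. Take $V=V_{m,0}=\Bbbk$, with $e_i=f_i=0$ and $\psi_i=u^{m_i}$. This is a module, and its character is the cluster monomial $X^m$.

For $P\in\Bbbk[u,x]$, define $e_ie_j(P)$ and $e_je_i(P)$ bilinearly, always feeding $u$ to $e_i$ and $x$ to $e_j$. Use the same notation for $f$.

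**Lemma 1.** Let $V$ be a simple module.

1. Its weights lie in one coset of $\sum\mathbb Zb_i$. On $V_m$ we have $\psi_i(u)=cu^{m_i}+(\text{lower powers})$, with $c$ a nonzero scalar.
2. $e_i(p)^2=f_i(p)^2=0$.
3. If $i\ne j$ and $b_{ij}\ge0$, then $e_ie_j(P)=-e_je_i(R_{ij}P)$ and $f_if_j(R_{ij}P)=-f_jf_i(P)$.

*Proof.* Choose a linear height function on weights with value $1$ on each $b_i$. The coefficients of the $\psi_i$ of nonzero degree commute and are nilpotent. So there is a homogeneous $v\neq0$, of a weight $g$ of minimal height, with $\psi_i(u)v\in\Bbbk^\times u^{g_i}v$ for all $i$. All the $f$'s kill $v$. By (M2) and (M3), the words in the $e$'s applied to $v$ span a submodule, hence all of $V$. Part 1 now follows from (M2).

Similarly, a nonzero homogeneous vector killed by all the $f$'s generates $V$ under the $e$'s and $\psi$'s, so it has minimal height. By induction on height, an operator that raises height and commutes with all the $f$'s is therefore zero.

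This applies to $e_i(p)^2$, because $\psi_i$ commutes with $e_i$. It also applies to $e_ie_j(P)+e_je_i(R_{ij}P)$. Indeed, the commutator of $f_t(p)$ with this operator is
$$\delta_{ti}\operatorname{Res}_u p(u)\big(\psi_i(u)e_j(P)-e_j(R_{ij}P)\psi_i(u)\big)+\delta_{tj}\operatorname{Res}_x p(x)\big(\psi_j(x)e_i(R_{ij}P)-e_i(P)\psi_j(x)\big).$$
Both terms vanish, by (M2) and $R_{ij}R_{ji}=1$. For the statements about $f$, exchange $e$ with $f$ and $R$ with $R^{-1}$, and reverse the height. ∎

## 4. Mutation of modules

**Theorem 2.** Let $R$ be a kernel for $\alpha$, and suppose that $\mu_k\alpha$ is coherent. There is a kernel $R'$ for $\mu_k\alpha$ such that, for every $R$-module $V$, some $R'$-module $V'$ for the mutated seed has $\chi(V')=\chi(V)$ in the ambient skew field.

*Proof of Theorem B.* A cluster monomial is a character in its own seed, by the Example. Apply Theorem 2 along a path to any other seed. The coefficients of the expansion there are dimensions of vector spaces. ∎

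The rest of this section proves Theorem 2. The kernel $R'$ will depend only on $R$ and $k$. By passing to composition factors, we may therefore assume that $V$ is simple. Write $e,f,\psi$ for $e_k,f_k,\psi_k$, and use $z$ for their variable.

### 4.1. A space containing both $V$ and $V'$

The subspace $V^{(r)}=\bigoplus_{m_k=r}V_m$ is stable under $e,f,\psi$. Let $O$ be the commutative algebra generated by the coefficients of $\psi$ on $V^{(r)}$. It commutes with $e$ and $f$, so we allow their arguments to have coefficients in $O$. By Lemma 1 and (M0), $\psi$ has invertible leading coefficient at $z^r$, and its other coefficients are nilpotent. Hence
$$O[z^{\pm1}]=\psi O[z]\oplus z^{r-1}O[z^{-1}].\tag{3}$$

By Lemma 1, the exterior algebra $\bigwedge_O(\psi O[z])$ acts on $V^{(r)}$ through $\psi p\mapsto f(p)$. Define
$$\mathbb V^{(r)}=\textstyle\bigwedge_O(O[z^{\pm1}])\otimes_{\bigwedge_O(\psi O[z])}V^{(r)},\qquad \mathbb V=\bigoplus_r\mathbb V^{(r)} .$$
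Let $c(g)$ be left multiplication by the Laurent polynomial $g$. Thus $\mathbb V$ is generated from $V$ by the operators $c(g)$, subject to $c(g)^2=0$ and $c(\psi p)v=f(p)v$ for $v\in V$.

For polynomials $p$, define $O$-linear operators $a(p)$ and $\beta(p)$ on $\mathbb V$ by
$$\begin{aligned}a(p)|_V&=e(p),&\{a(p),c(g)\}&=\operatorname{Res}(pg),\\ \beta(p)|_V&=0,&\{\beta(p),c(g)\}&=\operatorname{Res}(pg\psi^{-1}).\end{aligned}\tag{4}$$
These rules respect the relation $c(\psi p')v=f(p')v$. For $a$ this is (M3), and for $\beta$ it is $\operatorname{Res}(pp')=0$.

The $a$'s and $\beta$'s square to zero and anticommute with one another, since their squares and anticommutators commute with $c$ and kill $V$. We have $c(z^j)=0$ for large $j$, and each vector is killed by $a(z^j)$ and $\beta(z^j)$ for large $j$. So power series in $z$ are allowed as arguments.

The bigrading extends to $\mathbb V$. On $\mathbb V^{(r)}$ it is given by:

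| operator | weight | degree |
|---|---|---|
| $c(z^j)$ | $-b_k$ | $d_k(2j+1-r)$ |
| $a(z^j)$ | $b_k$ | $d_k(2j+1+r)$ |
| $\beta(z^j)$ | $b_k$ | $d_k(2j+1-r)$ |

Now set
$$V'=\bigcap_p\ker a(p)\subset\mathbb V .$$
A vector of $V'$ of weight $m$ in $\mathbb V$ is given the new weight $\varphi(m)$, and keeps its degree.

**Lemma 3.** $V'$ is finite-dimensional, and $\chi(V')=\chi(V)$.

*Proof.* By (3), and by the canonical anticommutation relations between $a(z^j)$ and $c(z^{-j-1})$, we have
$$\textstyle\bigwedge(c(z^j):j<r)\otimes V^{(r)}=\mathbb V^{(r)}=\bigwedge(c(z^j):j<0)\otimes (V'\cap \mathbb V^{(r)}).$$
Choose $J\ge|r|$ with $e(z^j)=0$ for $j\ge J$. On both sides, the common kernel of the $a(z^j)$ with $j\ge J$ is obtained by keeping only the generators with $j\ge-J$. This proves finiteness.

Now cancel the common factors in the bigraded dimensions. For $r\geq0$, the bigraded dimension of $V'\cap\mathbb V^{(r)}$ is that of $V^{(r)}$ multiplied by
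$$\prod_{0\le j<|r|}\big(1+q^{d_k(2j+1-|r|)/2}y\big),$$
where $y$ shifts weights by $-b_k$. For $r<0$ the same holds with the two spaces exchanged. The two formulas in (1) give the claim. ∎

### 4.2. Extending operators from $V$ to $\mathbb V$

Extend scalars to a commutative $\Bbbk$-algebra $A$. Call a polynomial in $A[z]$ *distinguished* if its leading coefficient is a unit and its other coefficients are nilpotent. Such a polynomial is a unit of $A[z^{\pm1}]$.

Let $\rho=\rho_+/\rho_-$ and $\tau=\tau_+/\tau_-$, where $\rho_\pm,\tau_\pm$ are distinguished and one member of each pair is $1$. Constants are put into $\rho_+$ and $\tau_-$.

An **intertwiner of type $(\rho,\tau)$ and sign $\varepsilon=\pm1$** is an $A$-linear operator $T$ on $\mathbb V_A$ such that, for all $g$ and $p$,
$$\begin{aligned}\psi T&=\rho\tau\,T\psi,& c(\rho g)T&=\varepsilon Tc(g),\\ a(\rho_-p)T&=\varepsilon Ta(\rho_+p),&\beta(\tau_+p)T&=\varepsilon T\beta(\tau_-p).\end{aligned}\tag{5}$$
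Write $\beta_{[l]}=\beta(1)\beta(z)\cdots\beta(z^{l-1})$, and define $a_{[l]}$ likewise.

**Lemma 4.** Let $l=\deg\tau_+$ and $\eta=(-1)^l\varepsilon$. An intertwiner of given type and sign is determined by the map
$$T^\flat=\beta_{[l]}T|_{V_A}:V_A\to V_A.$$
Conversely, an $A$-linear map $S:V_A\to V_A$ equals $T^\flat$ for some such $T$ if
$$\psi S=\rho\tau S\psi,\qquad e(\rho_-p)S=\eta Se(\rho_+p),\qquad f(\tau_-p)S=\eta Sf(\tau_+p).\tag{6}$$

*Proof.* Put $\gamma_j=c(\psi z^j/\tau_+)$. Division by $\tau_+$ shows that $\mathbb V_A=\bigwedge(\gamma_j:j<l)\otimes V_A$. Since $\{\beta(\tau_+z^i),\gamma_j\}=\delta_{j,-i-1}$, we get
$$W:=\bigcap_p\ker\beta(\tau_+p)=\mathcal E\otimes_A V_A,\qquad \mathcal E=\textstyle\bigwedge_A(\gamma_0,\dots,\gamma_{l-1}).$$

The entry $\{\beta(z^i),\gamma_j\}=\operatorname{Res}(z^{i+j}/\tau_+)$ is zero for $i+j<l-1$ and a unit for $i+j=l-1$. So $\beta_{[l]}:W\to V_A$ extracts the coefficient of $\gamma_0\cdots\gamma_{l-1}$, up to a unit. Hence $w\mapsto(\xi\mapsto\beta_{[l]}\xi w)$ identifies $W$ with the coinduced module $\operatorname{Hom}_A(\mathcal E,V_A)$. By adjunction:

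> $(*)$ For either sign $\varepsilon$, the map $D\mapsto\beta_{[l]}D$ is a bijection from the $A$-linear maps $D:V_A\to W$ satisfying $\gamma_jD=\varepsilon Df(z^j)$ for $0\le j<l$ onto $\operatorname{End}_A(V_A)$.

If $l>0$ then $\tau=\tau_+$. So (5) shows that the restriction of an intertwiner to $V_A$ is such a map $D$. This restriction determines $T$, which proves uniqueness.

For existence, let $D$ correspond to $S$ under $(*)$. We claim that
$$\psi D=\rho\tau D\psi,\qquad c(\psi\tau_-p)D=\varepsilon Df(\tau_+p),\qquad a(\rho_-p)D=\varepsilon De(\rho_+p).\tag{7}$$
In each equation, the difference of the two sides maps into $W$ and, by (6), is killed by $\beta_{[l]}$. It remains to check that the difference satisfies the condition in $(*)$ for some sign.

This is immediate for the first difference, with sign $\varepsilon$, and for the second, with sign $-\varepsilon$. Let $Y$ be the third difference. The first equation of (7) gives
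$$\{\gamma_j,a(\rho_-p)\}D=D\operatorname{Res}(z^j\rho_+p\,\psi)=D\{f(z^j),e(\rho_+p)\},$$
and hence $\gamma_jY=-\varepsilon Yf(z^j)$. This proves (7).

Combining (7) with the condition in $(*)$ gives $c(\psi p/\tau)D=\varepsilon Df(p)$ for every polynomial $p$. Therefore the formula
$$T\,c(g_1)\cdots c(g_s)v=\varepsilon^s c(\rho g_1)\cdots c(\rho g_s)Dv\qquad(g_i\in A[z^{\pm1}])\tag{8}$$
respects the defining relations of $\mathbb V_A$. It satisfies the first two equations of (5). For each of the last two, the difference $Y$ of the two sides vanishes on $V_A$, and (4) gives $Yc(g)=-\varepsilon c(\rho g)Y$. So $Y=0$. ∎

By (5), $a(\rho_-p)$ kills $TV'_A$. It follows that $a_{[\deg\rho_-]}T$ preserves $V'_A$.

### 4.3. The new operators

For $j\ne k$, put $Q_j(z,x)=R_{kj}(z,x)^{-1}$ if $l_j>0$, and $Q_j=1$ otherwise. This is a polynomial of degree $l_j$ in $z$.

Write $e_{j,r}=e_j(x^r)$ and $f_{j,r}=f_j(x^r)$. Choose $\nu$ so that these vanish for $r\ge\nu$ and every $u^\nu\psi_j(u)$ is a polynomial. Over $\Bbbk[x]/(x^\nu)$ and $\Bbbk[y]/(y^\nu)$ respectively, set
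$$E_j=\sum_{r<\nu}e_{j,r}\,x^{\nu-1-r},\qquad F_j=\sum_{r<\nu}f_{j,r}\,y^{\nu-1-r}.$$
Then $e_j(p)$ is the coefficient of $x^{\nu-1}$ in $p(x)E_j$, and similarly for $f_j$.

By Lemma 1 and (M1)–(M2), the following operators satisfy (6). Coherence is what makes the polynomials $\rho_\pm,\tau_\pm$ available.

| $S$ | $\rho$ | $\tau$ | extension | sign $\varepsilon$ |
|---|---|---|---|---|
| $E_j$ | $R_{kj}(z,x)$ | $1$ | $\hat E_j$ | $-1$ |
| $F_j$ | $1$ | $R_{kj}(z,y)^{-1}$ | $\hat F_j$ | $-(-1)^{l_j}$ |
| $u^\nu\psi_j(u)$ | $R_{kj}(z,u)$ | $R_{kj}(z,u)^{-1}$ | $u^\nu\hat\psi_j(u)$ | $(-1)^{l_j}$ |

In the last row we work over $\Bbbk[u]/(u^M)$ for every $M$. By uniqueness the extensions are compatible, and they define $\hat\psi_j\in u^{-\nu}\operatorname{End}(\mathbb V)[[u]]$.

On $V'$, define
$$E'_j=a_{[l_j]}\hat E_j,\qquad F_j'=\hat F_j,\qquad\psi_j'=a_{[l_j]}\hat\psi_j\qquad(j\ne k),$$
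$$e_k'(p)=c(p),\qquad f_k'(p)=\beta(p),\qquad\psi_k'=\psi^{-1}.$$
Recover $e'_j(p)$ and $f'_j(p)$ from $E_j'$ and $F_j'$ as above. We now check the axioms, up to signs that are removed in §4.8.

### 4.4. Axiom (M3)

Put $s_{ij}=(-1)^{l_i+l_j+l_il_j}$, and note that $l_k=0$. We claim that
$$f_j'(p')e_i'(p)+s_{ij}\,e'_i(p)f_j'(p')=\delta_{ij}\operatorname{Res}(pp'\psi_i').\tag{9}$$
If $k\in\{i,j\}$, this is immediate from (4) and (5).

Let $i,j\ne k$, and work over $A=\Bbbk[x,y]/(x^\nu,y^\nu)$. The operator
$$H=\hat F_j\hat E_i+(-1)^{l_j}\hat E_i\hat F_j$$
is an intertwiner of type $(R_{ki}(z,x),R_{kj}(z,y)^{-1})$ and sign $(-1)^{l_j}$. Since $\hat E_i$ preserves $V_A$ and anticommutes with $\beta$, axiom (M3) for $V$ gives
$$H^\flat=F_jE_i+E_iF_j=\delta_{ij}\operatorname{Res}_u(\Delta\psi_i),\qquad\Delta=\sum_{r,s<\nu}u^{r+s}x^{\nu-1-r}y^{\nu-1-s}.$$

Both $(u-x)\Delta$ and $(u-y)\Delta$ are divisible by $u^\nu$. So inside $\operatorname{Res}_u(\Delta\hat\psi_i)$, multiplication by a power series in $u$ can be replaced by multiplication by its value at $x$ or at $y$. For $i=j$, it follows that $\operatorname{Res}_u(\Delta\hat\psi_i)$ is an intertwiner of the same type and sign as $H$. Lemma 4 now gives
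$$H=\delta_{ij}\operatorname{Res}_u(\Delta\hat\psi_i).$$
Apply $a_{[l_i]}$, use $a_{[l_i]}\hat F_j=(-1)^{l_i(1+l_j)}\hat F_ja_{[l_i]}$, and restrict to $V'$. This gives (9).

### 4.5. A formula for $\psi_i'$, and axiom (M1)

Let $i\ne k$. Let $\sigma_i$ be the expansion of $R_{ki}(z,u)$ in powers of $z$; it is a unit of $\Bbbk[u^{\pm1}][[z]]$. By (M2), the formula
$$\Psi_i\,c(g_1)\cdots c(g_s)v=c(\sigma_ig_1)\cdots c(\sigma_ig_s)\psi_i(u)v$$
defines an automorphism of $\mathbb V[u^{\pm1}]$. These automorphisms, taken in independent variables, commute with each other and with $\psi$. As at the end of the proof of Lemma 4,
$$\Psi_ic(g)=c(\sigma_ig)\Psi_i,\qquad a(p)\Psi_i=\Psi_ia(\sigma_ip),\qquad\beta(p)\Psi_i=\Psi_i\beta(\sigma_ip).\tag{10}$$
In particular $\Psi_i^{\pm1}$ preserves $V'[u^{\pm1}]$.

For a function $h(z)$, put
$$\operatorname{Nm}_i^u(h)=\prod_{Q_i(\xi,u)=0}h(\xi),$$
counting roots with multiplicity. This is the determinant of multiplication by $h$ modulo $Q_i(z,u)$. Since $Q_i(0,u)$ is a nonzero monomial, $\operatorname{Nm}_i^u(\psi)$ is an invertible Laurent polynomial in $u$.

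**Lemma 5.** On $V'$ we have $\psi_i'(u)=\operatorname{Nm}^u_i(\psi)\,\Psi_i$.

*Proof.* If $l_i=0$, then $\hat\psi_i=\Psi_i$ by (8).

Let $l=l_i>0$ and $Q=Q_i(z,u)$. In this proof $1/Q$ is expanded in powers of $u$. Choose $h\in\Bbbk[u^{\pm1}][z]$ such that $\theta=1-hQ$ is divisible by a high power of $z$. Then $\psi\theta$ is a polynomial in $z$, and $f(\theta p)=0$ for all $p$. With $\gamma_j=c(\psi z^j/Q)$, put
$$\delta_j=c(\psi\theta z^j/Q)=\gamma_j-c(\psi hz^j),\qquad\omega=\delta_0\cdots\delta_{l-1}.$$

The $\delta_j$ and the $\gamma_j$ have the same anticommutators with $\beta$. So $\omega$ maps $V$ into the common kernel of the $\beta(Qp)$. Moreover, $\beta_{[l]}\omega$ acts on $V$ as the nonzero constant
$$\kappa=(-1)^{\binom l2}\det\big(\operatorname{Res}(z^{s+t}/Q)\big)_{0\le s,t<l}.$$
Since $\delta_j\omega=0$, on $V$ we have
$$\gamma_j\omega\psi_i=(-1)^l\omega f(hz^j)\psi_i=(-1)^l\omega\psi_if(hQz^j)=(-1)^l\omega\psi_if(z^j).$$
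Clear the poles in $u$ and apply $(*)$ modulo each power of $u$. This gives $\hat\psi_i=\kappa^{-1}\omega\psi_i$ on $V$.

The operators $\hat\psi_i\Psi_i^{-1}$ and $\kappa^{-1}\omega$ thus agree on $V$. Both commute with every $c(g)$ up to the sign $(-1)^l$, so they agree on $\mathbb V$. On $V'$ we obtain
$$\psi_i'\Psi_i^{-1}=\kappa^{-1}a_{[l]}\omega=\frac{\det\big(\operatorname{Res}(z^{s+t}\psi\theta/Q)\big)}{\det\big(\operatorname{Res}(z^{s+t}/Q)\big)}=\operatorname{Nm}_i^u(\psi\theta).$$
The last equality holds because $(p,p')\mapsto\operatorname{Res}(pp'/Q)$ is a perfect pairing on polynomials modulo $Q$. Finally, $\theta\equiv1$ modulo $Q$. ∎

Hence the $\psi_i'$ are invertible Laurent polynomials, and they satisfy (M1).

### 4.6. Axiom (M2)

We show that (M2) holds with kernels $R^\sharp_{ij}$. If $k\in\{i,j\}$, it holds with $R^\sharp_{ij}=R_{ij}^{-1}$, by (5), (10) and Lemma 5.

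Let $i,j\ne k$. Work over $A=\Bbbk(u)[x]/(x^\nu)$, using $x$ as the variable of both $E_j$ and $F_j$. By (10), conjugation by $\Psi_i$ preserves the intertwiners of each type and sign. Put $\lambda=\operatorname{Nm}^x_j(R_{ki}(z,u))$. This is the determinant of $\sigma_i$ on the free module $A[[z]]/(Q_j(z,x))$.

On vectors killed by all $\beta(Q_jp)$, replacing each factor $\beta(z^s)$ of $\beta_{[l_j]}$ by $\beta(\sigma_iz^s)$ multiplies the product by $\lambda$. Therefore
$$(\Psi_i\hat E_j\Psi_i^{-1})^\flat=R_{ij}E_j,\qquad(\Psi_i\hat F_j\Psi_i^{-1})^\flat=\lambda R_{ij}^{-1}F_j .$$
Apply the uniqueness in Lemma 4, and then the same determinant rule for $a_{[l_j]}$. On $V'$ this gives
$$\Psi_iE_j'=\lambda^{-1}R_{ij}E_j'\Psi_i,\qquad\Psi_iF_j'=\lambda R_{ij}^{-1}F_j'\Psi_i .$$

We also have $\psi E_j'=R_{kj}E_j'\psi$ and $\psi F_j'=R_{kj}^{-1}F_j'\psi$. By Lemma 5, (M2) holds with
$$R^\sharp_{ij}(u,x)=R_{ij}(u,x)\,\frac{\operatorname{Nm}_i^u(R_{kj}(z,x))}{\operatorname{Nm}_j^x(R_{ki}(z,u))}.\tag{11}$$
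Clearly $R^\sharp_{ij}(u,x)R^\sharp_{ji}(x,u)=1$. The fraction in (11) is as follows.

- If $b_{ik},b_{kj}>0$, it is a constant times the resultant $\prod_{R_{kj}(\xi,x)=0}R_{ik}(u,\xi)$. Put $u=s^{d_i}$ and $x=1$. A root $\xi=t^{d_k}$ contributes the divisor $[t]\alpha_{ik}$, for any of the $d_k$ choices of $t$, counted with multiplicity. So the total divisor is $\alpha_{ik}\alpha_{kj}/d_k$.
- If $b_{ik},b_{kj}<0$, exchanging $i$ and $j$ gives the divisor $-\alpha_{ik}\alpha_{kj}/d_k$.
- In all other cases it is constant. When $l_i,l_j>0$ this is the symmetry of the resultant. For $i=j$ the constant is $(-1)^{l_i}$.

Since $s_{ij}=s_{ji}$ and $s_{ii}=(-1)^{l_i}$, the family $R'_{ij}=s_{ij}R^\sharp_{ij}$ is a kernel for $\mu_k\alpha$.

### 4.7. Axiom (M0)

For the index $k$, this follows from the table in §4.1, because $\varphi(m)_k=-m_k$.

Let $j\neq k$. Give $z$ degree $2d_k$, and give the variable of index $j$ degree $2d_j$. Axiom (M0) for $V$ says that on $V_m$ the operators $E_j,F_j$ have degree $w_j(m)=d_j(m_j+2\nu-1)$, and $\psi_j$ has degree $2d_jm_j$. Note that
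$$w_j(m-b_k)-w_j(m)=d_kb_{kj}.$$
We claim that on $\mathbb V_m$:

| operator | weight | degree |
|---|---|---|
| $\hat E_j$ | $b_j$ | $w_j(m)$ |
| $\hat F_j$ | $-b_j-l_jb_k$ | $w_j(m)+d_kl_jm_k$ |
| $\Psi_j$ | $0$ | $2d_jm_j$ |

On $V$, only $\hat F_j$ with $l=l_j>0$ needs an argument. Let $r=m_k$. On $\mathbb V^{(r+l)}$, the operator $\beta_{[l]}$ has weight $lb_k$ and degree $-d_klr$. There $\gamma_s$ has degree $d_k(2s+1+r-l)$, which is the degree of $f(z^s)$ on $V^{(r)}$ plus $d_kb_{kj}$. So the component of $\hat F_j|_V$ with the claimed weight and degree still corresponds to $F_j$ under $(*)$. By uniqueness it is all of $\hat F_j|_V$.

The claim passes from $V$ to $\mathbb V$ by (8) and (10). Moving $\hat E_j$ or $\hat F_j$ past a factor $c(g)$ changes the degree of that factor by $d_kb_{kj}$. Moving $\Psi_j$ past it changes the degree by $2d_kb_{kj}$. These are exactly the required amounts.

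Finally, in $E_j'=a_{[l_j]}\hat E_j$ the first factor adds weight $l_jb_k$ and degree $d_kl_jm_k$, while $\operatorname{Nm}^u_j(\psi)$ has degree $2d_kl_jm_k$. Axiom (M0) for $V'$ now follows from
$$d_j\varphi(m)_j=d_jm_j+d_kl_jm_k,\qquad b_j'=\varphi(b_j+l_jb_k).$$

### 4.8. Signs

The weights of $V'$ lie in one coset of $\sum\mathbb Zb_i'$, and the $b_i'$ are linearly independent. So there are functions $\epsilon_j$ on this coset, with values $\pm1$, such that $\epsilon_j(m+b_i')=s_{ij}\epsilon_j(m)$.

Regard them as operators, and replace $f_j',\psi_j'$ by $\epsilon_jf_j',\epsilon_j\psi_j'$. Then (9) becomes (M3), and (M2) holds with the kernel $R'$. Axioms (M0) and (M1) are unaffected. Together with Lemma 3, this proves Theorem 2. ∎

## 5. Existence of lifts: proof of Theorem A

Let $\mu_a\subset\Bbbk^\times$ be the group of $a$th roots of unity, and let $G=\mu_L$. All lifts below are supported in $G$:
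$$\alpha_{ij}=\sum_{h\in G/\mu_{d_{ij}}}n_h[h]Z_{d_{ij}},\qquad\sum_hn_h=d_ib_{ij}/d_{ij}\in\mathbb Z .$$

### Case (a)

Take $\Bbbk$ of characteristic $p$. Call a lift *balanced* if, in each entry, the integers $n_h$ differ from one another by at most $1$. A balanced lift exists: for $i<j$, distribute the required sum as evenly as possible. A balanced lift is coherent, because a positive and a negative integer differ by at least $2$.

Let $i,j,k$ be distinct and put $e=\operatorname{lcm}(d_i,d_j,d_k)$. By (2), the element $\alpha_{ik}\alpha_{kj}/d_k$ lies in $Z_e\mathbb Z[G]$. Since $L/e$ is a power of the characteristic, $\mu_e=G$. So this element is invariant under $G$, and adding or subtracting it changes all the $n_h$ by the same integer.

Mutation therefore preserves balanced lifts, and $B$ is liftable. ∎

### Case (b)

Take $\Bbbk=\mathbb C$. To a lift $\alpha$ attach a quiver $\Gamma(\alpha)$ with vertices $(i,\xi)$, where $\xi\in G/\mu_{d_i}$. The signed number of arrows from $(i,\xi)$ to $(j,\eta)$ is the coefficient of $[\xi\eta^{-1}]$ in $\alpha_{ij}$. The group $G$ acts on this quiver, and there are no arrows inside an orbit.

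If $\alpha$ is coherent, then $\Gamma(\mu_k\alpha)$ is obtained from $\Gamma(\alpha)$ by mutating at all vertices over $k$. Indeed, the coefficients of $\alpha_{ik}\alpha_{kj}/d_k$ count the paths of length two through that orbit.

We may assume that $B$ is acyclic. Start with any coherent lift $\alpha^0$ supported in $G$; then $\Gamma^0=\Gamma(\alpha^0)$ is acyclic. Let $\alpha$ be reached from $\alpha^0$ by mutations, with all earlier lifts on the path coherent. We must show that $\alpha$ is coherent. We use three known facts.

- The $c$-vectors of a seed reached from $\Gamma^0$ are $c_x=\pm\underline{\dim}\,M_x$, where the $M_x$ are exceptional representations of $\Gamma^0$ that form an exceptional sequence in some order [ST, Theorem 1.1].
- The exchange matrix of that seed is $\langle c_x,c_y\rangle-\langle c_y,c_x\rangle$, up to one global sign [NZ].
- If $M,M'$ are indecomposable and $\operatorname{Ext}^1(M',M)=0$, then a nonzero map $M\to M'$ is injective or surjective [HR, Lemma 4.1].

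Our seed is $G$-invariant, and exceptional representations are determined by their dimension vectors. So $G$ permutes the $M_x$, and the sign of $c_x$ is constant on orbits.

For $x\ne y$, write $x\rightsquigarrow y$ if $\operatorname{Hom}(M_x,M_y)$ or $\operatorname{Ext}^1(M_x,M_y)$ is nonzero. This relation has no cycles. As $G$ is finite, it has no path from an orbit to itself, since the translates of such a path would close up into a cycle. Hence $T_i=\bigoplus_\xi M_{(i,\xi)}$ is rigid. Also, for $i\ne j$ we may assume, after exchanging them, that
$$\operatorname{Hom}(T_j,T_i)=\operatorname{Ext}^1(T_j,T_i)=0.$$

If $\operatorname{Hom}(T_i,T_j)=0$, then all the numbers $\langle M_{(i,\xi)},M_{(j,\eta)}\rangle$ are $\le0$.

Otherwise, some map $M_{(i,\xi)}\to M_{(j,\eta)}$ is injective or surjective. Translating it by $G$, we see that $T_i$ embeds in a power of $T_j$, or that $T_j$ is a quotient of a power of $T_i$. In both cases (V) gives $\operatorname{Ext}^1(T_i,T_j)=0$, so all those numbers are $\ge0$.

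Thus the coefficients of $\alpha_{ij}$ have a common sign. ∎

### Case (c)

The construction $\alpha\mapsto\Gamma(\alpha)$ gives every quiver without 2-cycles that has a $G$-action with orbits $G/\mu_{d_i}$ and no arrows inside an orbit. For coherent $\alpha$, these are the split quivers of Fei's two-acyclic ramified modulations, with ramification degrees $L/d_i$. His signed bimodule multiplicities are our $n_h$, and his mutation is orbit mutation. He calls a modulation *good* if these multiplicities stay sign-coherent under all mutation sequences.

By [F, Theorem E], every matrix in $\mathfrak P$ has a good modulation for every compatible choice of ramification degrees. So every matrix in $\mathfrak P$ is liftable over $\mathbb C$. ∎

## 6. A consequence, and the limit of the method

Let $V$ be a rigid representation of an acyclic valued quiver over $\mathbb F_q$. Rupel proved that $|\mathrm{Gr}_e(V)|$ is given by a polynomial in $q$, and conjectured that its coefficients are nonnegative [R2, Corollary 1.2 and Conjecture 1.3]. His conjecture also has a unimodality clause, which we do not address.

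**Corollary.** These counting polynomials lie in $\mathbb N[q]$.

*Proof.* Suppose first that $V$ is indecomposable. By [R2, Theorem 1.1], the polynomial is, up to a power of $q^{1/2}$, a coefficient of a quantum cluster variable with principal coefficients. So Theorem A(b) applies.

If $V=V_1\oplus V_2$, send a subrepresentation to the pair $(U_1,U_2)$ formed by its intersection with $V_1$ and its image in $V_2$. The fibres are the spaces $\operatorname{Hom}(U_2,V_1/U_1)$. By (V), each has $q^{\langle U_2,V_1/U_1\rangle}$ elements, a number that depends only on dimension vectors. Induction on the number of summands finishes the proof. ∎

**A matrix that is not liftable.** Take $d=(1,2,1,3)$ and the oriented four-cycle with $b_{12}=2$, $b_{23}=1$, $b_{34}=3$, $b_{41}=1$ and $b_{13}=b_{24}=0$. Up to transposition, this is the non-unfoldable example of [LZ].

For any coherent lift, mutation at $2$ and $4$ gives $\alpha_{13}=[h]Z_2-[h']Z_3$. Coherence would force $s^2-h^2$ to divide $s^3-h'^3$, which is impossible in every characteristic. So Theorem B does not decide the conjecture for this matrix.
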